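\documentclass[reqno,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\r{\mathbb{R}}
\def\rn{\mathbb{R}^n}
\def\sn{\mathbb{S}^n}
\def\eps{\varepsilon}
\def\vr{\varrho}
\def\im{\int_M}
\def\idm{\int_{\partial M}}
\def\dv{\,\mathrm{dv}}
\def\ds{\,\mathrm{d}\sigma}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}

\begin{document}

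\title[Infinitely many sign-changing solutions]{Infinitely many sign-changing solutions to the Yamabe problem on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a positive compact Riemannian manifold with boundary. We study the critical boundary-value problem whose positive solutions give conformal metrics with constant positive scalar curvature and a prescribed constant mean curvature. In the absence of symmetries, sign-changing solutions were known only in dimensions $n\geq7$, under a curvature condition at the boundary.

We prove that, if $3\leq n\leq7$, there are infinitely many sign-changing solutions on every such manifold and for every value of the mean curvature. The same holds in all dimensions if $M$ is locally conformally flat, and for $n=8,9$ if the boundary has a nonumbilic point. As a consequence, a nonumbilic point yields a sign-changing solution in every dimension $n\geq3$. The proof combines a reduction which is uniform in the number of bubbles with a minmax argument on configuration spaces.
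\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary, and let $b\in\r$. This paper concerns the problem
\begin{equation}\label{problem}
\begin{cases}
-\Delta u+c_nRu=a_n|u|^{\frac4{n-2}}u&\text{on }M,\\
\partial_\nu u+d_nhu=b|u|^{\frac2{n-2}}u&\text{on }\partial M.
\end{cases}
\end{equation}
Here $R$ is the scalar curvature, $h$ and $\nu$ are the mean curvature and the outer unit normal of $\partial M$, and $a_n:=n(n-2)$, $c_n:=\frac{n-2}{4(n-1)}$, $d_n:=\frac{n-2}2$.

If $u$ is a positive solution, then $u^{4/(n-2)}g$ has constant scalar curvature and constant boundary mean curvature. For $\partial M=\emptyset$ this is the Yamabe problem; see \cite{lp}. The case with boundary goes back to Cherrier \cite{che} and Escobar \cite{e1}. Arbitrary values of $b$ were treated by Han and Li \cite{hl0,hl} and by Chen, Ruan and Sun \cite{crs}, whose results include all dimensions $n\leq7$.

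Much less is known about solutions that change sign. On the round sphere there are infinitely many, by the work of Ding \cite{ding} and of del Pino, Musso, Pacard and Pistoia \cite{dmpp}, which relies on symmetries. For closed manifolds which are not locally conformally flat, Ammann and Humbert \cite{ah} found a least energy sign-changing solution if $n\geq11$. Premoselli and Vétois \cite{pv} showed that this minimization fails near the round metric if $n\leq10$.

For \eqref{problem}, Clapp, Pellacci and Pistoia obtained a least energy sign-changing solution when $n\geq7$ and $\partial M$ has a nonumbilic point, first for $b\geq0$ in \cite{cpp} and then for $b<0$ in \cite{cppneg}. In \cite{cppcap} they used symmetries to find sign-changing solutions on spherical caps, for certain values of $n$ and $b$. A result of Ho and Pyo for $b=0$, also in high dimensions, is discussed in \cite{cpp}.

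As in \cite{cpp}, we assume throughout that $M$ is \emph{positive}, that is, the form
$$\mathscr Qu:=\im(|\nabla u|^2+c_nRu^2)\dv+\idm d_nhu^2\ds$$
is coercive on $H^1(M)$. We prove the following result.

\begin{theorem}\label{thm:main}
Let $b\in\r$ and assume one of the following:
\begin{itemize}
\item[$(a)$] $3\leq n\leq7$;
\item[$(b)$] $n\in\{8,9\}$ and $\partial M$ contains a nonumbilic point, or a point where the Weyl tensor of $M$ is not zero;
\item[$(c)$] $M$ is locally conformally flat.
\end{itemize}
Then \eqref{problem} has infinitely many sign-changing solutions. More precisely, there are sign-changing solutions $u_j$ which converge in $L^1(M)$ to a positive solution and satisfy $\min_Mu_j\to-\infty$.
\end{theorem}

No symmetry or nondegeneracy is assumed, and $(a)$ involves no geometric condition besides positivity. Case $(c)$ includes every spherical cap, for all $n$ and $b$. Using \cite{cpp,cppneg} for $n\geq10$, we remove the restriction on the dimension from the existence statement in those papers.

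\begin{corollary}\label{cor:nonumbilic}
If $\partial M$ has a nonumbilic point, then \eqref{problem} has a sign-changing solution for every $n\geq3$ and every $b\in\r$. It has infinitely many if $n\leq9$.
\end{corollary}

Let $\mu_1(M)$ be the mountain pass level of \eqref{problem}, and let $B_b$ be the geodesic ball in the unit sphere $\sn$ whose boundary has mean curvature $\frac b{n-2}$. Theorem \ref{thm:main} follows from the next criterion and from known estimates for $\mu_1(M)$.

\begin{theorem}\label{thm:criterion}
Assume that $n\leq9$ or that $M$ is locally conformally flat. Assume also that
\begin{equation}\label{eq:HL}
\mu_1(M)<\mu_1(B_b)\qquad\text{or}\qquad M\text{ is conformally equivalent to }B_b.
\end{equation}
Then the conclusion of Theorem \ref{thm:main} holds.
\end{theorem}

The proof also applies when there is no boundary.

\begin{corollary}\label{cor:closed}
Let $M$ be a closed positive manifold. If $3\leq n\leq9$ or $M$ is locally conformally flat, then $-\Delta u+c_nRu=a_n|u|^{4/(n-2)}u$ has infinitely many sign-changing solutions. Together with \cite{ah}, this gives a sign-changing solution on every closed positive manifold of dimension $n\neq10$.
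\end{corollary}

Our strategy is the following. Subtracting a bubble of scale $\eps$ from a positive solution $v$ costs an energy of order $t=\eps^{(n-2)/2}$. In \cite{ah,cpp} the curvature compensates for this cost, which is possible only in high dimensions. We compensate for it with the mutual attraction of a large number $k$ of bubbles of the same sign. If they have weights $t_i$ and interior centers $\xi_i$, the energy is, up to constants and lower order terms,
$$\sum_it_iv(\xi_i)-\frac12\sum_{i,j}t_it_j\Gamma_{ij},\qquad \Gamma_{ij}\approx d(\xi_i,\xi_j)^{2-n}\text{ for }i\neq j.$$
We justify this expansion uniformly in $k$. When the centers have equal weights and lie on a set of codimension two, the expression is at most $C/\log k$. A theorem of Borsuk--Ulam type shows that a family of such configurations cannot be deformed below a certain positive level. This gives a critical point at a small positive level, where the expansion is valid.

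Solutions of the form ``a positive solution minus many bubbles'' were introduced in \cite{dmpp}, where symmetry determines the centers. The use of the attraction of many bubbles in a topological argument comes from Bahri and Coron \cite{bc}. The Borsuk--Ulam argument is the one behind Gromov's waist theorem \cite{g,me}. Analyticity was used by Robert and Vétois \cite{rv} to glue one bubble to a degenerate solution.

We point out two limitations. First, we do not claim that our solutions have least energy. The least nodal level of \cite{cpp} is in fact not attained on $B_b$ (see \cite{cppneg}), a manifold covered by Theorem \ref{thm:main}. Second, we do not settle whether \emph{every} positive manifold carries a sign-changing solution. The cases left open have $n\geq8$, umbilic boundary, and are not locally conformally flat. For $n=8,9$ only \eqref{eq:HL} is missing, whereas for $n\geq10$ the Weyl tensor enters the expansion above.

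In Section \ref{sec:setting} we describe the variational setting. Section \ref{sec:reduced} is devoted to the reduction. In Section \ref{sec:minmax} we carry out the minmax argument and prove the results stated above. The topological lemma is proved in the appendix.

\section{The variational setting}\label{sec:setting}

Set $p:=\frac{2n}{n-2}$, $q:=\frac{2(n-1)}{n-2}$ and $\gamma:=(n-2)|\mathbb S^{n-1}|$. The solutions of \eqref{problem} are the critical points of
$$J(u):=\frac12\mathscr Qu-\frac{a_n}p\im|u|^p-\frac bq\idm|u|^q.$$
Let $\cN:=\{u\neq0:J'(u)u=0\}$. Then $\mu_1(M)=\inf_\cN J$, and minimizers are solutions \cite[Section 2]{cpp}. We write $\cK$ for the set of positive minimizers. If $X$ is a conformal vector field tangent to $\partial M$, we put $Xu:=\langle X,\nabla u\rangle+\frac{n-2}{2n}(\operatorname{div}X)u$. The conformal invariance of $J$ gives
\begin{equation}\label{eq:KW}
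J'(u)[Xu]=0\qquad\text{for all }u\in\cC^2(M).
\end{equation}

We use the following known facts.

\begin{proposition}\label{prop:known}
\begin{itemize}
\item[$(i)$] If $\mu_1(M)<\mu_1(B_b)$, then $\cK$ is nonempty and compact in $\cC(M)$.
\item[$(ii)$] Each of the assumptions $(a)$, $(b)$, $(c)$ of Theorem \ref{thm:main} implies \eqref{eq:HL}.
\item[$(iii)$] If $M=B_b$, then $\cK$ contains a constant $u_0$, and the kernel of $J''(u_0)$ consists of the functions $Xu_0$ with $X$ as above.
\end{itemize}
\end{proposition}

Statement $(i)$ follows from the Palais--Smale condition below $\mu_1(B_b)$ \cite[Lemma 2.1]{crs} and elliptic regularity \cite{che}. Statement $(ii)$ is proved in \cite{hl} if $n\geq5$ and there is a nonumbilic point, and in \cite[Sections 3--5]{crs} otherwise. In the locally conformally flat umbilic case, the positive mass theorem required in \cite[Section 3]{crs} holds in all dimensions by \cite{e1,sy}. For the kernel in $(iii)$ see, for instance, \cite[Lemma 2.1]{gkmw}.

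From now on we assume the hypotheses of Theorem \ref{thm:criterion}. If $M$ is conformally equivalent to $B_b$, we take $M=B_b$.

We embed $M$ isometrically in a closed $n$-manifold, with distance $d$. All measures below have the form $\mu=\rho_1\dv+\rho_2\ds$ with bounded densities, and a function $\rho$ on $M$ is identified with $\rho\dv$. Let $f(s):=a_n|s|^{p-2}s$ and $f_\partial(s):=b|s|^{q-2}s$. For $u\in\cC(M)$ set
$$N(u):=f(u)\dv+f_\partial(u)\ds,\qquad N'(u):=f'(u)\dv+f'_\partial(u)\ds.$$
Let $\cL:H^1(M)\to H^1(M)^*$ be the isomorphism defined by $\mathscr Q$, so that $J'(u)=\cL u-N(u)$, and let $G:=\cL^{-1}$. The kernel of $G$ is bounded by $Cd(x,y)^{2-n}$; see \cite[Appendix B]{as}. Hence
$$\|G\mu\|_\infty\leq C[\mu],\qquad\text{where}\quad[\mu]:=\sup_{x\in M}\int d(x,y)^{2-n}\,\mathrm d|\mu|(y).$$
Moreover, $G$ maps measures with uniformly bounded densities into a compact subset of $\cC(M)$.

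The elements of $\cK$ may be degenerate. To deal with this, we use a finite-dimensional manifold of approximate solutions. Set $F_0:=\gamma^{-1}(J-\mu_1(M))$. The symbol $\perp$ refers to $L^2(M)$.

\begin{lemma}\label{lem:Y}
There exist $\kappa>0$, a finite-dimensional submanifold $\cY$ of $\cC(M)$ whose closure is a compact set of positive functions in $H^1(M)$, and a smooth family of subspaces $E_v$, $v\in\overline\cY$, of a finite-dimensional space $E\subset\cC^\infty(M)$, with the following properties.
\begin{itemize}
\item[$(a)$] $0\leq F_0<\kappa$ on $\cY$, and $\{v\in\cY:F_0(v)\leq\kappa'\}$ is nonempty and compact for $0\leq\kappa'<\kappa$. A function $v\in\cY$ solves \eqref{problem} if and only if $F_0(v)=0$.
\item[$(b)$] $J'(v)\in E_v$ and $v\perp E_v$ for every $v\in\overline\cY$.
\item[$(c)$] If $v\in\overline\cY$, $e\in E_v$, $w\in\cC(M)$, $w\perp E_v$ and $w=G[N'(v)w+e]$, then $w=0$ and $e=0$.
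\end{itemize}
\end{lemma}

\begin{proof}
If $M=B_b$, take $\cY:=\{u_0\}$, $\kappa:=1$ and $E=E_{u_0}:=\ker J''(u_0)$. Then $(a)$ and $(b)$ are clear, since $\im Xu_0=0$. Testing the equation in $(c)$ with $e$ gives $e=0$, and then $w=0$.

Now let $\mu_1(M)<\mu_1(B_b)$. Fix a bounded open neighborhood $\mathcal U$ of $\cK$ in $\cC(M)$ whose elements have a common positive lower bound. Let $E$ be spanned by the first eigenfunctions of $\cL e=\lambda e\dv$. The embeddings of $H^1(M)$ into $L^2(M)$ and $L^2(\partial M)$ are compact, so we may take $\dim E$ so large that $J''(v)$ is positive definite on $E^\perp$ for all $v\in\mathcal U$. Let $\Pi$ be the $L^2$-projection onto $E$. As $E$ contains a positive function, $\Pi v\neq0$ on $\mathcal U$. Set
$$y(v):=\frac{\Pi v}{\|\Pi v\|_{L^2}},\qquad E_v:=E\cap y(v)^\perp,\qquad\cY_0:=\{v\in\mathcal U\cap H^1(M):J'(v)\in E_v\}.$$
Then $(b)$ holds on $\cY_0$, so $\cK\subset\cY_0\subset\cN$. For $v\in\cY_0$ we have
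$$J''(v)[v,v]=-(q-2)\mathscr Qv-(p-q)a_n\im v^p<0.$$
Therefore $J''(v)$ is nondegenerate on $E_v^\perp=\r v\oplus E^\perp$, which gives $(c)$.

The map $v\mapsto GN(v)$ is real analytic on $\mathcal U$ and has compact derivative. We apply the implicit function theorem to
$$v=G[N(v)+e],\qquad\Pi v\in\r y,\qquad e\in E\cap y^\perp,$$
with parameter $y$ in the unit sphere of $E$. By $(c)$, $\cY_0$ is an analytic submanifold of $\cC(M)$ and $y$ is a local diffeomorphism from $\cY_0$ to this sphere. On $\cY_0$ the function
$$J(v)=\frac{a_n}n\im v^p+\frac b{2(n-1)}\idm v^q$$
is analytic, $F_0\geq0$, and $F_0^{-1}(0)=\cK$. By the \L ojasiewicz gradient inequality \cite{lo}, $\cK$ has a compact neighborhood $\mathcal V$ in $\cY_0$ that contains no other critical points of $F_0|_{\cY_0}$. Choose $0<\kappa<\inf_{\partial\mathcal V}F_0$ and set $\cY:=\{v\in\mathcal V:F_0(v)<\kappa\}$. Then $(a)$ holds.
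\end{proof}

If $M\neq B_b$, we give $\cY$ the metric $g_\cY$ pulled back by $y$. We write $\Pi_v$ for the $L^2$-projection onto $E_v$, and we fix $0<a\leq A$ such that
$$a\leq v\leq A\qquad\text{for all }v\in\overline\cY.$$

\section{The reduced energy}\label{sec:reduced}

The bubble $U(y):=(1+|y|^2)^{(2-n)/2}$ solves $-\Delta U=f(U)$ in $\rn$. The solutions of $-\Delta Z=f'(U)Z$ that vanish at infinity are spanned by
$$Z_0:=\frac{|y|^2-1}{|y|^2+1}\,U,\qquad Z_\alpha:=-\partial_\alpha U,\quad1\leq\alpha\leq n;$$
see \cite{be}. The function $Z_0$ is the derivative at $t=1$ of $t(\eps^2+|y|^2)^{(2-n)/2}$, where, here and below,
$$\eps:=t^{2/(n-2)}.$$
Since the integral of $f$ of this function is $\gamma t$, we have $\int_{\rn}f'(U)Z_0=\gamma$. Also $\int_{\rn}f'(U)Z_\alpha=0$ for $\alpha\geq1$.

We use conformal normal coordinates \cite[Section 5]{lp}. There are metrics $g_\xi=\Lambda_\xi^{4/(n-2)}g$, depending smoothly on $\xi\in M$, with $\Lambda_\xi(\xi)=1$ and $\nabla\Lambda_\xi(\xi)=0$, such that in $g_\xi$-normal coordinates at $\xi$
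$$\partial_{\hat r}\log\det g_\xi=O(\hat r^{\,m+1}),\qquad R_{g_\xi}=O(\hat r^{\,m}),\qquad\hat r=\hat r_\xi:=\mathrm{dist}_{g_\xi}(\cdot,\xi).$$
If $n\leq9$ we take $m=2$. If $n\geq10$ we take $m=n$. This is possible because $M$ is then locally conformally flat, and the Taylor coefficients of $\Lambda_\xi$, being uniquely determined, are those of a flat metric.

Fix a smooth function $\chi:\r\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and a small $r_0>0$. Let $\delta(x):=d(x,\partial M)$ and
$$d_*(x,\xi)^2:=d(x,\xi)^2+4\delta(x)\delta(\xi).$$
In a half-space, $d_*$ is the distance from $x$ to the mirror image of $\xi$. In general,
$$\max\{d(x,\xi),\,\delta(x)+\delta(\xi)\}\leq d_*(x,\xi)\leq d(x,\xi)+2\delta(\xi).$$
For $t>0$ and $\xi$ in the interior of $M$ we define
$$U_{t,\xi}:=\chi(\hat r_\xi/r_0)\,\Lambda_\xi\,t\,(\eps^2+\hat r_\xi^2)^{\frac{2-n}2},\qquad H(\cdot,\xi):=\chi(d_*/r_0)\,d_*^{\,2-n}.$$

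Let $\mathrm{Conf}_k$ be the space of $k$-tuples of distinct interior points of $M$, and let
$$\cX_k:=\cY\times(0,\infty)^k\times\mathrm{Conf}_k,\qquad\text{with the metric}\quad g_\cY+\sum_i\big(t_i^{-2}\mathrm dt_i^2+\eps_i^{-2}g_{\xi_i}(\xi_i)\big).$$
Note that $g_{\xi_i}(\xi_i)=g(\xi_i)$. For $(v,t,\xi)\in\cX_k$ we write $U_i:=U_{t_i,\xi_i}$, $r_i:=d(\cdot,\xi_i)$, $d_{ij}:=d(\xi_i,\xi_j)$ and
\begin{equation}\label{eq:phi}
W:=\sum_i\big(U_i+t_iH(\cdot,\xi_i)\big),\qquad\tau:=\sum_it_i,\qquad\phi_i:=\sum_{j\neq i}t_jd_{ij}^{2-n}+\sum_jt_jH(\xi_i,\xi_j).
\end{equation}
We call $(v,t,\xi)$ \emph{admissible} if $\phi_i<6A$ for all $i$.

In this section all configurations are admissible and $\tau$ is small. \emph{Constants do not depend on $k$, and $o(1)$ denotes a quantity that tends to $0$ as $\tau\to0$, uniformly with respect to $k$, the configuration and the index $i$.} A measure $\mu$ is called \emph{negligible} if $[\mu]=o(1)$.

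Admissibility gives $d_{ij}\geq c\sqrt{\eps_i}$ and $\delta(\xi_i)\geq c\sqrt{\eps_i}$. So we can fix $c_0>0$ such that, with $\vr_i:=c_0\sqrt{\eps_i}$ and $D_i:=B(\xi_i,\vr_i)$, the concentric balls $4D_i$ are pairwise disjoint and lie in the interior of $M$. On $D_i$ we have $U_i\geq c$. Set
$$S:=\sum_jt_j(\vr_j+r_j)^{2-n},\qquad V_i:=\one_{D_i}f'(U_i)\asymp\one_{D_i}\,\eps_i^2(\eps_i+r_i)^{-4}.$$

\begin{lemma}\label{lem:field}
\begin{itemize}
\item[$(a)$] $S\leq C$, \ $\im S+\idm S\leq C\tau$, \ and \ $\sum_jt_j(\vr_j+r_j)^{\frac52-n}=o(1)$ uniformly on $M$.
\item[$(b)$] $|W-\sum_i\one_{D_i}U_i|\leq CS$ \ and \ $\|W\|_{L^1(M)}\leq C\tau$.
\item[$(c)$] For each fixed $L$, \ $W-U_i=\phi_i+o(1)$ on $B(\xi_i,L\eps_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a):$ Given $x$, let $\xi_i$ be a center nearest to $x$. Then $r_j(x)\geq d_{ij}/2$ for $j\neq i$, so $S(x)\leq c_0^{2-n}+2^{n-2}\phi_i$. The integral bounds are immediate. By Hölder's inequality, the last sum is at most $S^{1-s}\tau^s$ with $s=\frac1{2(n-2)}$.

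$(b):$ This follows from $U_j\leq Ct_jr_j^{2-n}$ and $d_*(\cdot,\xi_j)\geq c(\vr_j+r_j)$.

$(c):$ Let $x\in B(\xi_i,L\eps_i)$. For $j\neq i$, both $\eps_i/d_{ij}$ and $\eps_j/d_{ij}$ are $o(1)$, so
$$U_j(x)=t_jd_{ij}^{2-n}\big(1+o(1)+O(d_{ij})\big).$$
For every $j$ we have $d_*(\xi_i,\xi_j)\geq\delta(\xi_i)\geq\vr_i$, so $H(x,\xi_j)=H(\xi_i,\xi_j)+o(1)\,d_*(\xi_i,\xi_j)^{2-n}$. Now sum over $j$ and use $(a)$ at the point $\xi_i$.
\end{proof}

\begin{lemma}\label{lem:negligible}
\begin{itemize}
\item[$(a)$] If $\rho_1$, $\rho_2$ are uniformly bounded and are $o(1)$ in $L^1(M)$ and $L^1(\partial M)$ respectively, then $\rho_1\dv+\rho_2\ds$ is negligible.
\item[$(b)$] The potentials $I_i(x):=\im d(x,\cdot)^{2-n}V_i$ satisfy
$$I_i(x)\leq C\Big(1+\frac{r_i(x)}{\eps_i}\Big)^{-1/2}\qquad\text{and}\qquad\sum_{i:\,x\notin2D_i}I_i(x)=o(1).$$
\item[$(c)$] If $|\rho_i|\leq CV_i$ and, for each fixed $L$, $|\rho_i|\leq o(1)V_i$ on $B(\xi_i,L\eps_i)$, then $\sum_i\rho_i$ is negligible.
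\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ follows from Hölder's inequality.

$(b):$ The first bound follows by scaling from $\int_{\rn}|x-y|^{2-n}(1+|y|)^{-4}\,\mathrm dy\leq C(1+|x|)^{-1/2}$. Next,
$$\im V_i\leq C\eps_i^2\int_0^{\vr_i}(\eps_i+r)^{n-5}\,\mathrm dr\leq C\sqrt{\eps_i}\,t_i.$$
So the sum in $(b)$ is at most $C\max_i\sqrt{\eps_i}\,S(x)$.

$(c):$ A point belongs to at most one ball $2D_i$. By $(b)$, it is therefore enough to show that $[\rho_i]=o(1)$. This holds because $[V_i]\leq C$ and $[\one_{\{r_i>L\eps_i\}}V_i]\leq CL^{-2}$.
\end{proof}

\begin{lemma}\label{lem:errors}
Let $\beta_i:=v(\xi_i)-\phi_i$, and let $w\in\cC(M)$ be uniformly bounded. The following measures are negligible:
\begin{itemize}
\item[$(a)$] $\cL W-\sum_i\one_{D_i}f(U_i)$;
\item[$(b)$] $N(v-W)-N(v)+\cL W-\sum_i\beta_iV_i$;
\item[$(c)$] $N'(v-W+w)-N'(v+w)-\sum_iV_i$.
\end{itemize}
\end{lemma}

\begin{proof}
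$(a):$ By conformal covariance and the choice of $g_{\xi_i}$,
$$(-\Delta+c_nR)U_i=f(U_i)+O(r_i^mU_i)+O(t_i).$$
On $D_i$ we have
$$\frac{r_i^mU_i}{V_i}\leq C\eps_i^{\frac{n-6}2}(\eps_i+r_i)^{m+6-n}.$$
This is at most $C\eps_i+C\eps_i^{(10-n)/2}$ if $m=2$, and at most $C\eps_i$ if $m=n$. In both cases it is $o(1)$; this is the only use of the first hypothesis of Theorem \ref{thm:criterion}. So Lemma \ref{lem:negligible}$(c)$ applies to these terms. Outside $D_i$ we have $f(U_i)+r_i^mU_i\leq CU_i$. Hence the other terms add up to $O(S)$, which is negligible by Lemma \ref{lem:negligible}$(a)$.

We turn to $H(\cdot,\xi)$. Where $d_*\leq2r_0$, Taylor's formula for $\delta$ gives
$$\langle\nabla d^2,\nabla\delta\rangle=2(\delta-\delta(\xi))+O(d^2),\qquad d=d(\cdot,\xi).$$
Consequently $|\nabla d_*^2|^2=4d_*^2+O(d_*^3)$ and $\Delta d_*^2=2n+O(d_*)$, so that $|(-\Delta+c_nR)H|\leq Cd_*^{1-n}$. The standard convolution estimate yields
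$$\im d(x,\cdot)^{2-n}\,d_*(\cdot,\xi_j)^{1-n}\leq C\im d(x,\cdot)^{2-n}(\vr_j+r_j)^{\frac12-n}\leq C(\vr_j+r_j(x))^{\frac52-n}.$$
By Lemma \ref{lem:field}$(a)$, the interior part of $\sum_jt_j\cL H(\cdot,\xi_j)$ is negligible.

On $\partial M$ we have $\nu=-\nabla\delta$, \ $d_*(\cdot,\xi_j)=r_j\geq\delta(\xi_j)$ and $\eps_j\leq Cr_j^2$. Where $r_j$ is small,
$$\partial_\nu\hat r_{\xi_j}^2=2\delta(\xi_j)+O(r_j^2),\qquad\partial_\nu d_*^2=-2\delta(\xi_j)+O(r_j^2).$$
Thus $\partial_\nu U_j$ and $t_j\partial_\nu H(\cdot,\xi_j)$ equal $\mp(n-2)t_j\delta(\xi_j)r_j^{-n}+O(t_jr_j^{2-n})$, and their leading terms cancel. Hence $|\partial_\nu W+d_nhW|\leq CS$, and Lemma \ref{lem:negligible}$(a)$ applies.

$(b)$ and $(c):$ Outside $\bigcup_iD_i$, and in particular on $\partial M$, we have $0\leq W\leq CS$. The functions $f,f_\partial,f',f'_\partial$ are Hölder continuous with exponent $1/n$ on bounded sets. So this region is handled by $(a)$ and Lemma \ref{lem:negligible}$(a)$.

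On $D_i$, the function $\zeta_i:=v-W+U_i$ is bounded and $U_i\geq c$. Therefore
\begin{align*}
f(v-W)-f(v)+f(U_i)&=V_i\zeta_i+O(U_i^{p-3}+1),\\
f'(v-W+w)-f'(v+w)&=V_i+O(U_i^{p-3}+1).
\end{align*}
Lemma \ref{lem:negligible}$(c)$ applies to the remainders, because $U_i\to\infty$ on $B(\xi_i,L\eps_i)$. It also applies to $V_i(\zeta_i-\beta_i)$, by Lemma \ref{lem:field}$(c)$ and the equicontinuity of $\overline\cY$.
\end{proof}

Let $\psi_\alpha$ be the multiple of $\chi(2|y|)Z_\alpha$ for which $\int_{\rn}\psi_\alpha Z_{\alpha'}=\delta_{\alpha\alpha'}$, $0\leq\alpha,\alpha'\leq n$. Using an orthonormal frame at $\xi_i$, set
$$\psi_{i\alpha}(\exp_{\xi_i}(\eps_iy)):=\eps_i^{-2}\psi_\alpha(y),$$
extended by zero. Then $|\psi_{i\alpha}|\leq CV_i$. We look for $u\in\cC(M)\cap H^1(M)$, $\lambda_i\in\r^{n+1}$ and $\hat e\in E_v$ such that
\begin{equation}\label{eq:projected}
J'(u)=\sum_{i,\alpha}\lambda_{i\alpha}\psi_{i\alpha}+\hat e,\qquad\im(u+U_i)\psi_{i\alpha}=0\ \text{ for all }i,\alpha,\qquad u\perp E_v.
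\end{equation}
This problem does not depend on the frames. We give $\cC(M)\times(\r^{n+1})^k\times E_v$ the norm $\|w\|_\infty+\max_i|\lambda_i|+\|e\|_{L^2}$, and define on this space the operator
$$\cA(w,\lambda,e):=\Big(w-G\Big[N'(v)w+\sum_iV_iw+\sum_{i,\alpha}\lambda_{i\alpha}\psi_{i\alpha}+e\Big],\ \Big(\eps_i^{2-n}\im w\psi_{i\alpha}\Big)_{i,\alpha},\ \Pi_vw\Big).$$
It is Fredholm of index zero.

\begin{lemma}\label{lem:linear}
Consider a sequence of admissible configurations with $\tau\to0$, where $k$ may vary. Let $\beta_i$ be any uniformly bounded numbers, and let $(w,\lambda,e)$ be a bounded sequence such that
\begin{equation}\label{eq:linear}
\cA(w,\lambda,e)=\Big(G\Big[\sum_i\beta_iV_i\Big],\ \Big(-\beta_i\int_{\rn}\psi_\alpha\Big)_{i,\alpha},\ 0\Big)+o(1).
\end{equation}
Then $w\to0$ in $L^1(M)$ and in $L^1(\partial M)$, and $\max_i|\lambda_{i0}+\gamma\beta_i|\to0$. If all $\beta_i$ vanish, then $(w,\lambda,e)\to0$. Consequently, $\cA$ is invertible and $\|\cA^{-1}\|\leq C$ for $\tau$ small.
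\end{lemma}

\begin{proof}
It suffices to argue along subsequences. We have $w=\bar w+\sum_iw_i+o(1)$ in $\cC(M)$, where
$$\bar w:=G[N'(v)w+e],\qquad w_i:=G\Big[V_i(w+\beta_i)+\sum_\alpha\lambda_{i\alpha}\psi_{i\alpha}\Big],\qquad|w_i|\leq CI_i.$$
By Lemma \ref{lem:negligible}$(b)$, $w=\bar w+w_i+o(1)$ on $2D_i$, and $w=\bar w+o(1)$ outside $\bigcup_i2D_i$. This union does not meet $\partial M$ and has volume at most $C\tau$.

We may assume that $\bar w\to w_\infty$ and $v\to v_\infty$ uniformly, and that $e\to e_\infty\in E_{v_\infty}$. Then $w\to w_\infty$ in $L^1(M)$ and uniformly on $\partial M$. It follows that $w_\infty=G[N'(v_\infty)w_\infty+e_\infty]$ and $w_\infty\perp E_{v_\infty}$. By Lemma \ref{lem:Y}$(c)$, $w_\infty=0$ and $e_\infty=0$.

Now choose any index $i$ for each term of the sequence. We may assume that $\beta_i\to\beta$ and $\lambda_{i\alpha}\to\lambda_\alpha$. By elliptic estimates, we may also assume that $w_i(\exp_{\xi_i}(\eps_i\,\cdot))\to z$ locally uniformly in $\rn$. The limit satisfies $|z|\leq C(1+|y|)^{-1/2}$ and
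$$-\Delta z-f'(U)z=\beta f'(U)+\sum_\alpha\lambda_\alpha\psi_\alpha,\qquad\int_{\rn}(z+\beta)\psi_\alpha=0.$$
Testing with $\chi(|y|/L)Z_\alpha$ and letting $L\to\infty$ gives $\lambda_0=-\gamma\beta$ and $\lambda_\alpha=0$ for $\alpha\geq1$. If $\beta=0$, then $z$ is a combination of the $Z_\alpha$, and the orthogonality conditions give $z=0$. In that case the decay of $I_i$ implies $\|w_i\|_\infty\to0$. As the indices were arbitrary, the first assertions follow.

If the bound $\|(w,\lambda,e)\|\leq C\|\cA(w,\lambda,e)\|$ failed for arbitrarily small $\tau$, a normalized sequence would contradict the case $\beta_i=0$.
\end{proof}

\begin{proposition}\label{prop:reduction}
There exists $\eta>0$, independent of $k$, such that on the set
$$\cO_k:=\{(v,t,\xi)\in\cX_k:\tau<\eta,\ \phi_i<6A\text{ for all }i\}$$
problem \eqref{eq:projected} has a solution $u=u(v,t,\xi)$ which is of class $\cC^1$ and is invariant under permutations of the pairs $(t_i,\xi_i)$. Set
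$$F:=\gamma^{-1}\Big(J(u)-\mu_1(M)-\frac{ka_n}n\int_{\rn}U^p\Big).$$
Then the following statements hold.
\begin{itemize}
\item[$(a)$] $|u+\sum_i\one_{D_i}U_i|+|\lambda_i|+|\hat e|\leq C$ \ and \ $\|u-v\|_{L^1(M)}+\|u-v\|_{L^1(\partial M)}=o(1)$.
\item[$(b)$] $t_i|\lambda_i|\leq C|\nabla F|$. If $M\neq B_b$, then also $\|\hat e\|_{L^2}\leq C|\nabla F|$.
\item[$(c)$] We have
\begin{gather}
\big|\partial_{t_i}F-(v(\xi_i)-\phi_i)\big|\leq\frac a8,\label{eq:E1}\\
\Big|F-F_0(v)-\sum_it_i\Big(v(\xi_i)-\frac{\phi_i}2\Big)\Big|\leq\frac a8\,\tau.\label{eq:E2}
\end{gather}
\end{itemize}
\end{proposition}

\begin{proof}
Write $u=v-W+w$ and $\hat e=J'(v)+e$. Then \eqref{eq:projected} is the equation $\cF(w,\lambda,e)=0$, where
$$\cF:=\Big(w-G\Big[N(u)-N(v)+\cL W+\sum_{i,\alpha}\lambda_{i\alpha}\psi_{i\alpha}+e\Big],\ \Big(\eps_i^{2-n}\im(u+U_i)\psi_{i\alpha}\Big)_{i,\alpha},\ \Pi_vu\Big).$$
By Lemmas \ref{lem:errors}$(b)$ and \ref{lem:field}, $-\cF(0)$ equals the right-hand side of \eqref{eq:linear} with $\beta_i=v(\xi_i)-\phi_i$. Hence
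$$\mathsf x^1=(w^1,\lambda^1,e^1):=-\cA^{-1}\cF(0)$$
is bounded. By Lemma \ref{lem:linear}, $w^1=o(1)$ in $L^1(M)$ and $L^1(\partial M)$, and $\lambda^1_{i0}=-\gamma\beta_i+o(1)$.

Let $0<\varsigma\leq1$. At points $(w,\lambda,e)$ within distance $\varsigma$ of the segment $[0,\mathsf x^1]$, Lemmas \ref{lem:errors}$(c)$ and \ref{lem:negligible}$(a)$ give
$$\|\cF'-\cA\|\leq o(1)+C[N'(v+w)-N'(v)]\leq o(1)+C\varsigma^{1/n}.$$
Integrating along the segment, we get $\cF(\mathsf x^1)=o(1)$. Fix $\varsigma$ small. For $\tau$ small, $\mathrm{id}-\cA^{-1}\cF$ is a contraction of the ball of radius $\varsigma$ about $\mathsf x^1$. So $\cF$ has a unique zero in this ball, which lies at distance $o(1)$ from $\mathsf x^1$, and $\cF'$ is invertible there. This proves $(a)$ and
\begin{equation}\label{eq:lambda}
\lambda_{i0}=-\gamma(v(\xi_i)-\phi_i)+o(1).
\end{equation}
The point $\mathsf x^1$ depends continuously on $(v,t,\xi)$. So uniqueness and the implicit function theorem show that $u$ is invariant and of class $\cC^1$ with values in $\cC(M)$. By the equation, it is also of class $\cC^1$ with values in $H^1(M)$.

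$(b):$ Let $\partial_0:=t_i\partial_{t_i}$, and let $\partial_1,\dots,\partial_n$ be $\eps_i$ times the derivatives with respect to $\xi_i$ along the frame. We differentiate the constraints in \eqref{eq:projected}. This gives $\partial_{\alpha'}u\perp E_v$, \ $\partial_{\alpha'}u\perp\psi_{j\alpha}$ for $j\neq i$, and
$$\im\psi_{i\alpha}\,\partial_{\alpha'}u=-\im\psi_{i\alpha}\,\partial_{\alpha'}U_i-\im(u+U_i)\,\partial_{\alpha'}\psi_{i\alpha}=-t_i(\delta_{\alpha\alpha'}+o(1))+O(t_i^2).$$
Here we used that $\partial_{\alpha'}U_i=t_i^{-1}(Z_{\alpha'}(y)+o(1))$ on the support of $\psi_{i\alpha}$, and that $u+U_i$ is bounded there. Therefore
\begin{equation}\label{eq:dF}
\gamma\,\partial_\alpha F=J'(u)\partial_\alpha u=-t_i\big(\lambda_{i\alpha}+o(1)|\lambda_i|\big),
\end{equation}
which proves the first bound.

If $M\neq B_b$, then $\Pi u=s\,y(v)$ with $s\geq c$, by $(a)$. Under a variation of $v$ we have $\dot u\perp\psi_{i\alpha}$, so
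$$\gamma\dot F=\im\hat e\,\dot u=s\im\hat e\,\dot y.$$
As $\dot y$ is an arbitrary element of $E_v$, the second bound follows.

$(c):$ Estimate \eqref{eq:E1} follows from \eqref{eq:lambda} and \eqref{eq:dF} if $\eta$ is small. The functions $\phi_i$ are linear in $t$, so $(v,st,\xi)\in\cO_k$ for $0<s\leq1$. Let $s\to0$, with $k,v,t,\xi$ fixed. By \eqref{eq:projected},
$$J'(u)u=-\sum_{i,\alpha}\lambda_{i\alpha}\im\psi_{i\alpha}U_i\to0.$$
Hence, using $(a)$,
$$J(u)=\frac{a_n}n\im|u|^p+\frac b{2(n-1)}\idm|u|^q+\frac12J'(u)u\ \longrightarrow\ J(v)+\frac{ka_n}n\int_{\rn}U^p.$$
Thus $F(v,st,\xi)\to F_0(v)$. Integrating \eqref{eq:E1} along this ray gives \eqref{eq:E2}.
\end{proof}

\section{The minmax argument}\label{sec:minmax}

Fix $v_0\in\cY$ with $F_0(v_0)=0$. The next lemma provides two linked subsets of $\cX_k$.

\begin{lemma}\label{lem:link}
There exist a continuous map $\pi:M\to\r^2$, a constant $c>0$ and, for each large $k$ which is a power of $2$, a compact set $T_k\subset\mathrm{Conf}_k$, with the following properties. For $s_0>0$, let
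\begin{align*}
\cT&:=\{(v,t,\xi)\in\cX_k:v=v_0,\ t_1=\dots=t_k,\ \pi(\xi_1)=\dots=\pi(\xi_k)\},\\
\cD&:=\{(v,t,\xi)\in\cX_k:\tau=s_0,\ \xi\in T_k\}.
\end{align*}
\begin{itemize}
\item[$(a)$] $\sum_{i\neq j}d_{ij}^{2-n}\geq2c\,k^2\log k$ on $\cT$.
\item[$(b)$] Let $(\Psi_s)_{s\in\r}$ be a continuous flow on $\cX_k$ that commutes with permutations, moves each $\log t_i$ with bounded speed, and fixes all points whose component $v$ lies outside some compact subset of $\cY$. Then $\Psi_s(\cT)\cap\cD\neq\emptyset$ for every $s\geq0$.
\end{itemize}
\end{lemma}

The proof is given in Appendix \ref{app}.

\begin{proposition}\label{prop:ps}
For every small enough $\theta>0$ there exist $k\geq1$, $c_->0$ and a sequence in $\cO_k$ along which
$$\tau\leq4A\theta,\qquad F_0(v)\leq\min\{C\theta,\kappa/4\},\qquad F\geq c_-,\qquad|\nabla F|\to0,$$
where $C$ does not depend on $\theta$.
\end{proposition}

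\begin{proof}
Set $c_+:=aA\theta/4$. We take $\theta$ so small that $6A\theta\leq\eta$ and $c_++12A^2\theta\leq\kappa/4$. Put
$$\phi_0:=\frac\tau\theta,\qquad\Phi:=\max_{0\leq j\leq k}\phi_j,\qquad X_i:=t_i\partial_{t_i}\ \ (1\leq i\leq k),\qquad X_0:=\sum_{i=1}^kX_i.$$
Then $\{\Phi<6A\}\subset\cO_k$. Every $\phi_j$ is a nondecreasing function of each $t_i$.

\emph{Step 1. The energy on $\cT$ and $\cD$.} By \eqref{eq:E2} and Lemma \ref{lem:link}$(a)$,
\begin{equation}\label{eq:onT}
F\leq2A\tau-c\,\tau^2\log k\leq\frac{A^2}{c\log k}\qquad\text{on }\cT\cap\cO_k.
\end{equation}
We fix a power $k$ of $2$ for which the right-hand side is less than $c_+$. As $T_k$ is compact, we may fix $s_0\in(0,1)$ such that $\Phi\leq a/2$ on $\cD$. Then \eqref{eq:E2} gives
$$F\geq\frac{as_0}2=:2c_-\qquad\text{on }\cD.$$
Let $\cZ:=\{\Phi\leq4A,\ c_-\leq F\leq c_+\}$. On $\cZ$ we have $\tau\leq4A\theta$ and, by \eqref{eq:E2},
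$$F_0(v)\leq F+3A\tau\leq c_++12A^2\theta\leq\kappa/4.$$
So it suffices to prove that $\inf_\cZ|\nabla F|=0$. Assume, on the contrary, that $|\nabla F|\geq2\omega>0$ on $\cZ$.

\emph{Step 2. A flow.} We claim that in $\{\Phi<6A\}$, for $0\leq j\leq k$,
\begin{equation}\label{eq:exit}
X_jF\leq0\qquad\text{whenever }\phi_j\geq2A\text{ and }F\leq2c_+.
\end{equation}
For $j\geq1$ this follows from \eqref{eq:E1}. For $j=0$, estimates \eqref{eq:E1} and \eqref{eq:E2}, together with $F_0\geq0$, give
$$X_0F\leq2F-\sum_it_iv(\xi_i)+\frac{3a}8\tau\leq2F-\frac a2\tau\leq4c_+-aA\theta=0.$$

Using a partition of unity and averaging over permutations, we find a smooth invariant vector field $Y_0$ on $\cO_k$ with $|Y_0|\leq1$ and $Y_0F\leq0$, and with $Y_0F\leq-\omega$ on $\cZ$. Let $\chi_l(s):=\chi(\frac sA-l+1)$. This function equals $1$ for $s\leq lA$ and $0$ for $s\geq(l+1)A$. Define
$$Y:=\chi\Big(\frac{4F_0(v)}\kappa\Big)\Big(\chi_3(\Phi)\,Y_0+\chi_4(\Phi)\sum_{j=0}^k\big(1-\chi_2(\phi_j)\big)X_j\Big).$$
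This is an invariant, locally Lipschitz vector field on $\cX_k$. It vanishes where $\Phi\geq5A$ or $F_0(v)\geq\kappa/2$, and $|Y\log t_i|\leq3$.

Along a nonconstant trajectory, on a bounded time interval, $v$ stays in a compact subset of $\cY$ and the $\log t_i$ stay bounded. The bound $\Phi\leq5A$ then keeps $\xi$ in a compact subset of $\mathrm{Conf}_k$. So $Y$ generates a complete flow $\Psi_s$, which satisfies the assumptions of Lemma \ref{lem:link}$(b)$.

\emph{Step 3. The contradiction.} Given $s_1>0$, there exists $x\in\cT$ with $\Psi_{s_1}(x)\in\cD$. Where $\Phi\geq4A$, the field $Y$ is a nonnegative combination of the $X_j$, so $\Phi$ does not decrease along the flow. Since $\Phi\leq a/2$ on $\cD$, it follows that $\Phi(\Psi_s(x))\leq4A$ for $0\leq s\leq s_1$.

By \eqref{eq:onT}, $F(x)<c_+$. By \eqref{eq:exit}, $F$ does not increase along the trajectory. Hence $2c_-\leq F(\Psi_s(x))<c_+$ on $[0,s_1]$, so the trajectory lies in $\cZ$. In particular, the factors $\chi(4F_0/\kappa)$ and $\chi_4(\Phi)$ equal $1$ on it, and
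$$\omega\int_0^{s_1}\chi_3(\Phi)\,\mathrm ds\leq c_+.$$
If $\chi_3(\Phi)<1$, then $\phi_j>3A$ for some $j$, and $X_j$ has coefficient $1$ in $Y$. Therefore
$$\frac{\mathrm d}{\mathrm ds}\sum_i\log t_i\geq-k\chi_3(\Phi)+\big(1-\chi_3(\Phi)\big).$$
At $s=0$, \eqref{eq:onT} gives $t_i=\tau/k\geq c_-/(Ak)$. At $s=s_1$ we have $t_i\leq s_0<1$. Integrating, we obtain
$$s_1\leq(k+1)\frac{c_+}\omega+k\log\frac{Ak}{c_-}.$$
This is impossible for large $s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix a small $\theta>0$, and take $k$ and the sequence given by Proposition \ref{prop:ps}. After passing to a subsequence, we may assume that $v\to v_\theta\in\cY$, $t_i\to\bar t_i\geq0$, $\xi_i\to\bar\xi_i$ and $\hat e\to\bar e$. Let $I:=\{i:\bar t_i>0\}$. For $i\in I$, the point $\bar\xi_i$ is interior, and $\lambda_i\to0$ by Proposition \ref{prop:reduction}$(b)$. For $i\notin I$, $\lambda_i$ is bounded and $\psi_{i\alpha}\to0$ in $L^1(M)$.

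By Proposition \ref{prop:reduction}$(a)$, $u$ is bounded in $L^p(M)$ and in $L^\infty(\partial M)$. Testing \eqref{eq:projected} with $u$ shows that it is bounded in $H^1(M)$. So we may assume that $u\rightharpoonup u_\theta$ weakly in $H^1(M)$ and almost everywhere. Passing to the limit in \eqref{eq:projected} against smooth functions gives
$$J'(u_\theta)=\bar e.$$
By Proposition \ref{prop:reduction}$(a)$, $u_\theta$ is bounded, hence of class $\cC^2$, and
\begin{equation}\label{eq:limit}
\lim_{\theta\to0}\|u_\theta-v_\theta\|_{L^1(M)}=0,\qquad u_\theta(\bar\xi_i)\leq C-\frac1{\bar t_i}\leq C-\frac1{4A\theta}\quad\text{for }i\in I.
\end{equation}

We claim that $\bar e=0$. If $M\neq B_b$, this follows from Proposition \ref{prop:reduction}$(b)$. If $M=B_b$, Proposition \ref{prop:known}$(iii)$ gives a conformal field $X$, depending linearly on $\bar e$, with $Xu_0=\bar e$. From \eqref{eq:KW} and an integration by parts we get
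$$0=\im\bar e\,Xu_\theta=\|\bar e\|_{L^2}^2+\im\bar e\,X(u_\theta-u_0)\geq\|\bar e\|_{L^2}^2\big(1-C\|u_\theta-u_0\|_{L^1(M)}\big).$$
So $\bar e=0$ if $\theta$ is small. Thus $u_\theta$ solves \eqref{problem}.

Next, $I\neq\emptyset$. Otherwise $\tau\to0$ along the sequence, and Proposition \ref{prop:reduction}$(a)$ gives $u_\theta=v_\theta$. Then $F_0(v_\theta)=0$ by Lemma \ref{lem:Y}$(a)$, and $F\to0$ by \eqref{eq:E2}. This contradicts $F\geq c_->0$.

Since $v_\theta\geq a$, \eqref{eq:limit} shows that $u_\theta$ changes sign for small $\theta$, and that $\min_Mu_\theta\to-\infty$ as $\theta\to0$. Finally, $F_0(v_\theta)\leq C\theta$. So, along some sequence $\theta_j\to0$, $v_{\theta_j}$ converges uniformly to a positive solution, and $u_{\theta_j}$ converges to it in $L^1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
This follows from Theorem \ref{thm:criterion} and Proposition \ref{prop:known}$(ii)$.
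\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
If $M$ is not conformally equivalent to $\sn$, the theorems of Aubin and Schoen give $\mu_1(M)<\mu_1(\sn)$, and $\cK$ is nonempty and compact; see \cite{lp}. On $\sn$, the kernel of $J''(u_0)$ is the space of first spherical harmonics, which are the functions $Xu_0$. So the proof of Theorem \ref{thm:criterion} applies, with $\sn$ in place of $B_b$, with $H=0$, and with all boundary terms omitted. If $n\geq11$ and $M$ is not locally conformally flat, a sign-changing solution is given by \cite{ah}.
\end{proof}

\appendix

\section{The proof of Lemma \ref{lem:link}}\label{app}

The set $T_k$ and the parity argument in $(b)$ are adapted from \cite{g,me}.

\begin{proof}[Proof of Lemma \ref{lem:link}]
Take a smooth triangulation of $M$. Send its vertices to distinct points of $\r^2$, no three of them collinear, and extend affinely on each simplex. This defines $\pi$, which has rank two on every $n$-simplex.

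$(a):$ Each fiber of $\pi$ meets each $n$-simplex in a convex set of dimension at most $n-2$. So there exists $C_1$ such that, for $0<r\leq1$, every fiber can be divided into at most $C_1r^{2-n}$ sets of diameter at most $r$. Let $\xi_1,\dots,\xi_k$ lie in one fiber, and let $P(r)$ be the number of pairs $(i,j)$ with $i\neq j$ and $d_{ij}\leq r$. By the Cauchy--Schwarz inequality,
$$P(r)\geq\frac{k^2r^{n-2}}{C_1}-k\geq\frac{k^2r^{n-2}}{2C_1}\qquad\text{if }\ \frac{2C_1}k\leq r^{n-2}\leq1.$$
Therefore
$$\sum_{i\neq j}d_{ij}^{2-n}=(n-2)\int_0^\infty P(r)\,r^{1-n}\,\mathrm dr\geq\frac{k^2}{2C_1}\log\frac k{2C_1},$$
which proves $(a)$.

$(b):$ In the interior of an $n$-simplex, choose a three-dimensional affine ball, identified with $\{x\in\r^3:|x|<2\}$, on which $\pi(x)=\pi(0)+\pi_0x$ with $\pi_0:\r^3\to\r^2$ linear and onto.

Let $k=2^\ell$. We label the $k$ points by the words $i=i_1\cdots i_\ell$ in the letters $\pm1$, that is, by the leaves of a rooted binary tree. The other $k-1$ vertices are the words $o$ of length less than $\ell$, including the empty word. The automorphism group $\Sigma$ of the tree has order $2^{k-1}$ and acts freely on $\mathrm{Conf}_k$. For $(\omega_o)\in(\mathbb S^2)^{k-1}$ set
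\begin{equation}\label{eq:tree}
\xi_i:=\sum_{l=0}^{\ell-1}4^{-l}\,i_{l+1}\,\omega_{i_1\cdots i_l}.
\end{equation}
These points are distinct. If $o$ has length $l$, then $2\cdot4^{-l}\omega_o$ is the difference of the barycenters of the two subtrees issuing from $o$. So \eqref{eq:tree} embeds $(\mathbb S^2)^{k-1}$ as a $\Sigma$-invariant submanifold $T_k$ of $\mathrm{Conf}_k$.

Let $\r^k_0$ be the space of vectors in $\r^k$ with zero sum, and let a bar denote subtraction of the mean. Consider the equivariant map
$$\Theta:\cX_k\to\cY\times(\r^k_0)^3,\qquad\Theta(v,t,\xi):=\big(v,\ \overline{(\log t_i)_i},\ \overline{(\pi(\xi_i))_i}\big).$$
Then $\cT=\Theta^{-1}(v_0,0)$, and $\cD$ is a manifold of dimension $\dim\cY+3(k-1)$, which is the dimension of the target.

On $T_k$, the vector $\overline{(\pi(\xi_i))_i}$ is the image of $(\pi_0\omega_o)_o$ under a linear isomorphism $(\r^2)^{k-1}\to(\r^k_0)^2$. So it vanishes exactly when every $\omega_o$ is one of the two unit vectors in $\ker\pi_0$, and these zeros are nondegenerate. Hence $\Theta|_\cD$ takes the value $(v_0,0)$ transversally at exactly $2^{k-1}$ points. They form a single $\Sigma$-orbit.

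For each $s$, the map $\Theta\circ\Psi_{-s}|_\cD$ defines a continuous section of the bundle
$$\big(\cD\times\cY\times(\r^k_0)^3\big)/\Sigma\ \longrightarrow\ \cD/\Sigma.$$
Given $s_1\geq0$, the set of pairs $(s,x)\in[0,s_1]\times\cD$ with $\Psi_{-s}(x)\in\cT$ is compact. Indeed, on this closed set $v$ lies in a compact subset of $\cY$, $\xi\in T_k$, $\tau=s_0$ and $|\log t_i-\log t_j|\leq Cs_1$. So the mod $2$ intersection number of these sections with the constant section $(v_0,0)$ is well defined and does not depend on $s$. It equals $1$ for $s=0$. Hence, for every $s\geq0$, there exists $x\in\cD$ with $\Psi_{-s}(x)\in\cT$.
\end{proof}

\end{document}
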